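\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\End}{\mathrm{End}\,}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Bd}{\mathsf{B}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}\ }

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Purity for isocrystals without Frobenius structure.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about Zariski--Nagata purity for the fundamental group defined by
convergent isocrystals. Let $k$ be a perfect field of characteristic $p>0$, let
$W=W(k)$, and let $X$ be a smooth connected variety over $k$. The category
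$\Isoc(X)$ of convergent isocrystals over $W[1/p]$ is Tannakian, and its group
$\pi_1^{\rm conv}(X)$ is a $p$-adic counterpart of the geometric fundamental
group. Finite \'etale covers are not affected by the removal of a closed subset
$Z$ of codimension $\geq 2$. The purity problem asks whether, likewise,
$$
\Isoc(X)\longrightarrow \Isoc(X\setminus Z)
$$
is an equivalence. Full faithfulness is elementary, so the question is whether an
isocrystal extends across $Z$.

The answer is known to be positive under either of two assumptions on the
isocrystal. Kedlaya \cite[5.3.3]{K1} proved it for isocrystals which are already
overconvergent along $Z$. Shiho \cite[Theorem 3.1]{Sh} proved it for isocrystals
with a Frobenius structure; see also \cite[Theorem 5.1]{K2}. Neither result
describes $\pi_1^{\rm conv}(X\setminus Z)$, and to our knowledge the problem has
remained open even for projective surfaces. For the removal of a divisor, Langer
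and Zhang \cite{LZ} recently showed that the map of fundamental groups is
surjective in the overconvergent theory, but need not be in the convergent one.

In this paper we prove that \emph{purity holds for every smooth proper $X$}, in
any dimension and with no Frobenius structure or lifting of $X$. Thus
$\pi_1^{\rm conv}(X\setminus Z)\simeq\pi_1^{\rm conv}(X)$. For an arbitrary smooth
$X$ we prove that a convergent isocrystal on $X\setminus Z$ extends to $X$ as soon
as it is overconvergent at infinity, with nothing assumed along $Z$. We also show
that \emph{purity fails for the affine plane}. So, unlike the theorems of Kedlaya
and Shiho, the result is global: extension across a point is forced by a condition
imposed far away from it.

Codimension two is the critical case already for formal vector bundles without
connection. In equal characteristic Baranovsky \cite{Ba}, building on \cite{SGA2},
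showed that they extend coherently across codimension three but not always across
codimension two, where the obstruction is measured by the connecting homomorphisms
between successive thickenings. We use the same technique, in the form of bounds
on the $p$-torsion of $H^1$. The bounds come from lattices stable under Berthelot's
operators of level $m$ \cite{Be1}; lattices of all levels were combined with global
boundedness, for a different purpose, by Esnault and Shiho \cite{ES}. Our main
estimate says that certain determinants vanish to order $O(p^m)$, so that the loss
of $p$-adic precision at level $m$ is bounded independently of $m$. This lets us
remove the obstructions by successive approximation.

Section 2 contains the notation, the counterexamples, and the estimates for
lattices, collected in Proposition \ref{estimates}. The extension result is Theorem
\ref{extension} in Section 3. In Section 4 we deduce the equivalences of
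categories, see Theorem \ref{equivalence}.

\section{Lattices in convergent isocrystals.}

\subsection{Setup}

Let $Y$ be an irreducible normal proper variety over $k$, let $X\subset Y$ be a
non-empty smooth open subset, and let $Z\subset Y$ be closed of codimension
$\geq 2$. Put $U=X\setminus Z$. We write $\Isoc^\dagger(V,V')$ for the category of
isocrystals on $V$ overconvergent within $V'\supset V$, so that
$\Isoc^\dagger(V,V)=\Isoc(V)$. These categories satisfy Zariski descent in $V'$
\cite[\S 2.3]{Be2}.

Until Section 4 we assume that $X$ is affine and has \'etale coordinates. Choose a
smooth formal lifting $\fX=\mathrm{Spf}\,A$ over $W$ with coordinates
$t_1,\dots,t_d$, and let $\fU\subset\fX$ be the open formal subscheme supported on
$U$. Put $\partial_l=\partial/\partial t_l$ and $\partial_l^{[n]}=\partial_l^n/n!$,
and use $\partial^{[\alpha]}$ for multi-indices. A bar denotes reduction modulo $p$.

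A convergent isocrystal on $U$ is a locally projective $\cO_\fU[1/p]$-module of
finite rank with an integrable connection such that
\begin{equation}\label{conv}
\|\partial^{[\alpha]}v\|\,\lambda^{|\alpha|}\to 0\qquad(|\alpha|\to\infty)
\end{equation}
for all local sections $v$ and all $\lambda<1$ \cite[2.2.13]{Be2}. This condition
can be checked on a dense open subset \cite[2.16]{Og}.

Fix a finite affine covering $\{\fU_i\}$ of $\fU$. We write $C^\bullet(F)$ for the
\v{C}ech complex of a sheaf $F$ on $\fU$, with $(\dd v)_{ij}=v_j-v_i$, and
$H^\bullet(F)$ for its cohomology. Since $Z$ has codimension $\geq 2$ we have
$H^0(\cO/p^n)=A/p^n$. Consequently $H^0(\cO)=A$, the group $H^1(\cO)$ is torsion
free, and $\Isoc(X)\to\Isoc(U)$ is fully faithful. Fix $f\in A$ such that
$\bar f\neq 0$ and $\bar f$ vanishes on $Z\cap X$. If $F$ is coherent and killed by
a power of $p$, every class in $H^1(F)$ is killed by a power of $f$, because the
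locus $\bar f\neq0$ in $U$ is affine.

Let $\cO_\eta$ be the completed local ring of $\fX$ at the generic point $\eta$. It
is a discrete valuation ring with uniformizer $p$. For a locally projective
$\cO_\fU[1/p]$-module $M$ put $M_\eta=M\otimes\cO_\eta$. A \emph{lattice} in $M$ is
the subsheaf $N$ of sections lying in a given $\cO_\eta$-lattice
$N_\eta\subset M_\eta$. These are exactly the reflexive coherent models of $M$; they
need not be locally free. Inclusions, duals and $\End$ are computed at $\eta$.
Since $X$ is affine, $H^0(N/p^c)$ spans $N_\eta/p$ for every $c\geq1$.

\medskip\noindent
\textbf{Definition.} A lattice $N$ is \emph{$b$-split modulo $p^c$} if there are
finitely many sections $x_s\in H^0(N/p^c)$ and $y_s\in H^0(N^\vee/p^c)$ with
$\sum_s x_s\otimes y_s=p^b$ in $(\End N)/p^c$. This condition is symmetric in $N$
and $N^\vee$.

\subsection{Examples.}

The first example is a convergent isocrystal on $\mathbb A^1$ which acquires a new
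horizontal section when a point is deleted. That full faithfulness theorems can
fail without Frobenius was discovered by Abe \cite{Ab}. What we need below is a
failure at a point where the isocrystal has no singularity.

\medskip\noindent
\textbf{Example 1.} For $j\geq1$ put $q_j=p^{j^2}$ and
$$
Q_j=\begin{pmatrix}x^{q_{j+1}-q_j}&p^j\\1&0\end{pmatrix},\qquad
R_j=Q_1\cdots Q_{j-1},\qquad G_j=R_j'R_j^{-1},
$$
where $R_1=1$ and the prime denotes $d/dx$. Then $p^jQ_j^{-1}$ is integral, and the
only non-zero entry of $Q_j'Q_j^{-1}$ is the derivative of $x^{q_{j+1}-q_j}$, which
is divisible by $p^{j^2}$. Hence $G_{j+1}-G_j=R_jQ_j'Q_j^{-1}R_j^{-1}$ is divisible
by $p^{j(j+1)/2}$, and $G=\lim G_j$ exists in $M_2(\mathbb Z_p\langle x\rangle)$.
Let $M$ be the free module with basis $e_1,e_2$ and connection $d-G\,dx$.

\begin{lemma}\label{line}
$M$ is a convergent isocrystal on $\mathbb A^1$. Over $\mathbb G_m$ it has a
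horizontal section $s\equiv x^{-q_1}e_1+x^{-q_2}e_2 \pmod p$.
\end{lemma}
\textit{Proof.} In the basis formed by the columns of $R_j$ the connection is
$d-H\,dx$, where
$$
H=R_j^{-1}(G-G_j)R_j=\sum_{i\geq j}(Q_j\cdots Q_{i-1})\,Q_i'Q_i^{-1}\,
(Q_j\cdots Q_{i-1})^{-1}.
$$
The $i$-th term has valuation at least $i^2-(j+\dots+(i-1))\geq j^2$. The Taylor
series $\Phi=\sum\Phi_n\tau^n$ of this basis satisfies $d\Phi/d\tau=-\Phi H(x+\tau)$
and $\Phi_0=1$. For the norm $\sup\|\Phi_n\|\lambda^n$, integration in $\tau$ has
norm at most $c_\lambda=\sup_n n\lambda^n$. Given $\lambda<1$, choose $j$ with
$p^{-j^2}c_\lambda<1$. Then $\Phi$ has finite norm, by successive approximation.
As $\lambda$ is arbitrary, \eqref{conv} follows.

Put $s_j=x^{-q_j}R_je_1$. Then $s_{j+1}-s_j=x^{-q_{j+1}}R_je_2$, and
$R_je_2=p^{j-1}R_{j-1}e_1$ for $j\geq 2$. So $s=\lim s_j$ exists in
$\mathbb Z_p\langle x,x^{-1}\rangle^2$ and is congruent to $s_2$ modulo $p$.
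Finally $s_j'-G_js_j=-q_jx^{-1}s_j$ tends to zero, so $s'=Gs$. $\square$

\medskip\noindent
\textbf{Example 2.} Let $X=\mathbb A^2$ with coordinates $x,y$, let $Z$ be the
origin, and let $F=M\boxtimes M$. Cover $\fU$ by $\fU_1=\{x\neq0\}$ and
$\fU_2=\{y\neq0\}$. Glue two copies of $F\oplus\cO[1/p]$ by the horizontal
automorphism $(v,a)\mapsto(v+a\,s(x)\otimes s(y),\,a)$. The result is a convergent
isocrystal $E$ of rank 5 on $U$.

\begin{lemma}\label{plane}
$E$ does not extend to a convergent isocrystal on $\mathbb A^2$.
\end{lemma}
\textit{Proof.} Suppose it does. The projection $E\to\cO[1/p]$ extends by full
faithfulness, and the extension is surjective since the unit object is simple. As
$\fX$ is affine, some global section maps to $1$. Therefore
$s(x)\otimes s(y)=v_1-v_2$ with $v_i\in F(\fU_i)$. Neither $v_1$ nor $v_2$ contains
a monomial in which both exponents are negative. But the coefficient of
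$x^{-q_2}y^{-q_2}e_2\otimes e_2$ in $s(x)\otimes s(y)$ is a unit. $\square$

\subsection{Estimates for lattices.}

A \emph{monomial of level $m$} is a product of operators $\partial_l^{[n]}$ with
$n\leq p^m$. Let $D_m$ be the ring generated by functions and these monomials. It
has a basis formed by the operators
\begin{equation}\label{basis}
\Big(\prod_l\lfloor\alpha_l/p^m\rfloor!\Big)\,\partial^{[\alpha]},
\end{equation}
see \cite[\S2.2]{Be1}. In particular it contains $\partial_l^{[n]}$ for
$n<p^{m+1}$. By the Leibniz rule, duals and tensor products of $D_m$-stable
$\cO_\eta$-lattices are $D_m$-stable. If $N$ is $D_m$-stable, a class in
$H^1(N/p^n)$ is called \emph{$m$-horizontal} if it is killed by $\partial_l^{[j]}$
for all $l$ and $1\leq j\leq p^m$.

The next lemma is a version of the bounds of Dwork and Robba \cite{DR}.

\begin{lemma}\label{hull}
Let $M$ be a convergent isocrystal of rank $\rho$ and $N\subset M$ a lattice. Then
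$D_mN_\eta$ defines a lattice $N_m$, and
$p^{\rho-1}N_{m+1}\subset N_m\subset N_{m+1}$. If $N$ is $D_j$-stable,
$v_1,\dots,v_\rho$ is a basis of $N_\eta$ and $m\geq j$, then $N_{m,\eta}$ is spanned
by the vectors $Pv_i$, where $P$ is a monomial of level $m$ and order
$\leq2\rho p^m$.
\end{lemma}
\textit{Proof.} We work at $\eta$. The factorials in \eqref{basis} decay
exponentially in $|\alpha|$, so $D_mN$ is bounded by \eqref{conv}.

The ring $D_{m+1}$ is generated by $D_m$ and the operators
$\theta_l=\partial_l^{[p^{m+1}]}$. They commute with all monomials, and
$[\theta_l,g]\in D_m$ for every function $g$. Hence the modules
$V_i=\sum_{|a|\leq i}\theta^aN_m$ are $D_m$-stable. Their images in $N_{m+1}/p$ form
an increasing chain of subspaces. The image of $V_0$ is non-zero, since $V_0$
generates $N_{m+1}$ over $D_{m+1}$. If $V_i$ and $V_{i+1}$ have the same image, then
$V_i+pN_{m+1}$ is $D_{m+1}$-stable and so equals $N_{m+1}$. By Nakayama's lemma,
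$$
N_{m+1}=\sum_{|a|\leq\rho-1}\theta^aN_m .
$$
Since $p\theta_l$ is a unit multiple of $(\partial_l^{[p^m]})^p\in D_m$, we get
$p^{\rho-1}N_{m+1}\subset N_m$. The last assertion follows by iterating the
displayed formula and applying the Leibniz rule, because
$(\rho-1)(p^{j+1}+\dots+p^m)\leq 2\rho p^m$. $\square$

\begin{lemma}\label{ideal}
Let $J\subset A/p^n$ be a $D_m$-stable ideal and $\mu$ a positive integer. Suppose
that $J$ contains an element $h$ such that $\bar h$ has multiplicity $\leq\mu p^m$
at every closed point of $X$. Then $\mu!\in J$.
\end{lemma}
\textit{Proof.} The functions $\partial^{[\alpha]}h$ with $|\alpha|\leq\mu p^m$ have
no common zero on $X$, so they generate the unit ideal. For these $\alpha$ the
product of factorials in \eqref{basis} divides $\mu!$, hence
$\mu!\,\partial^{[\alpha]}h\in J$. $\square$

\medskip
From now until the end of Section 3, $E$ is a convergent isocrystal of rank $r$ on
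$U$ which comes from $\Isoc^\dagger(U,Y\setminus Z)$. We assume that $\det E$ is
trivialized in that category. Let $M$ stand for either $E$ or $\End E$, with rank
$\rho$. In both cases we have a horizontal isomorphism
$\det:\wedge^\rho M\to\cO[1/p]$; for $\End E$ we take the canonical one. For a
lattice $N\subset M$ define $\nu(N)$ by
$\det(\wedge^\rho N_\eta)=p^{-\nu(N)}\cO_\eta$, and put $\det_N=p^{\nu(N)}\det$.
Enlarging $N$ does not decrease $\nu(N)$, and $\nu(\End\Lambda)=0$ for every lattice
$\Lambda\subset E$.

We now record what overconvergence gives at infinity. Let $\xi$ be one of the
finitely many prime divisors of $Y$ contained in $Y\setminus X$. Choose a smooth
affine open $V\subset Y\setminus Z$ meeting $\xi$, with \'etale coordinates, such
that $V\setminus U=V\cap\xi$ is a principal divisor $(\bar u)$. Lift $V$ to
$\mathrm{Spf}\,S$, lift $\bar u$ to $u\in S$, and lift the $\bar t_l$ to $S[1/u]$.
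Matching coordinates identifies $\mathrm{Spf}\,S\langle1/u\rangle$ with the open
subscheme of $\fU$ supported on $V\setminus\xi$. For $a\geq1$ consider the subring
$$
T=\Big\{\sum_{j\geq0}s_j\,(p/u^a)^j:\ s_j\in S\Big\}\subset
S\langle1/u\rangle\subset\cO_\eta .
$$
For large $a$, overconvergence says that $M$ comes from a finite module with
connection over the functions on $\{|u|\geq|p|^{1/a}\}$, and these functions lie in
$T[1/p]$. Let $M_\xi\subset M_\eta$ be the $T$-span of a finite set of generators of
that module.

The derivations of $S$ map $T$ into $p^{-1}T$. The Jacobian of the $t_l$ with
respect to coordinates on $S$ is a unit modulo $p$ in $S[1/u]$, hence a unit of
$T[1/p]$ for large $a$. We fix such an $a$. Then
$\partial_lM_\xi\subset p^{-\beta'}M_\xi$ for some $\beta'$. Since $p^n/n!$ is
integral, there is an integer $\beta\geq 1$ such that, for all $\xi$ and both
choices of $M$,
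\begin{equation}\label{beta}
\partial_l^{[n]}M_\xi\subset p^{-\beta n}M_\xi,\qquad
\det(M_\xi,\dots,M_\xi)\subset p^{-\beta}T .
\end{equation}
Increasing $\beta$, we may also assume that for $x,y_2,\dots,y_r\in E_\xi$ the
endomorphism $v\mapsto\det(v,y_2,\dots,y_r)\,x$ lies in $p^{-\beta}(\End E)_\xi$.

\medskip\noindent
\textbf{Definition.} A section $v\in H^0(N/p^c)$ has \emph{size} $\leq s$ if, for
every $\xi$, its image in $N_\eta/p$ is represented by an element of
$N_\eta\cap p^{-s}M_\xi$.

\medskip\noindent
Every section has finite size, because $M_\xi[1/p]$ is dense in the module of
sections of $M$ over $V\setminus\xi$. If a monomial $P$ of order $n$ maps $N$ into a
lattice $N'$, then by \eqref{beta} it maps sections of $N/p^c$ of size $\leq s$ to
sections of $N'/p^c$ of size $\leq s+\beta n$. The properness of $Y$ is used only in
the following lemma.

\begin{lemma}\label{mult}
There is a constant $\kappa$ with the following property. Let $N\subset M$ be a
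lattice with $\nu(N)\geq0$. Let $w_1,\dots,w_\rho\in H^0(N/p^c)$ have size $\leq s$
and form a basis of $N_\eta/p$. Put $h=\det_N(w_1,\dots,w_\rho)\in A/p^c$. Then
$\bar h$ has multiplicity $\leq\kappa(s+1)$ at every closed point of $X$.
\end{lemma}
\textit{Proof.} Fix $\xi$ and put $n=\rho s+\beta$. By \eqref{beta} and
$\nu(N)\geq0$, the non-zero function $\bar h$ is the reduction of some
$g\in\cO_\eta\cap p^{-n}T$. By the definition of $T$, the element $u^{an}p^ng$ is
congruent modulo $p^{n+1}\cO_\eta$ to an element of $S$. That element lies in
$S\cap p^n\cO_\eta=p^nS$. So $\bar h$ has a pole of order $\leq an$ along $\xi$.

Thus $\bar h$ has poles of order $\leq n'$ along all the $\xi$, where $n'$ is at
most a constant times $s+1$. If $I\subset\cO_Y$ is the ideal of their union, then
$\bar hI^{n'}\subset\cO_Y$ by normality. Fix a normal projective compactification
$X'$ of $X$. The valuation $\mathrm{ord}$ of any boundary divisor of $X'$ has a
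centre on $Y$, so $\mathrm{ord}(\bar h)\geq-n'\,\mathrm{ord}(I)$. Therefore the polar
divisor of $\bar h$ on $X'$ has degree $O(s+1)$ in a fixed projective embedding. The
divisor of zeros has the same degree, and this bounds its multiplicities. $\square$

\begin{prop}\label{estimates}
There is an integer $b\geq1$ with the following property. For every $c\geq 1$ there
are an integer $m_0$ and a $D_{m_0}$-stable lattice $\Lambda\subset E$ such that, if
$\cA_m$ denotes the largest $D_m$-stable lattice contained in $\End\Lambda$, then
for all $m\geq m_0$:
\begin{enumerate}
\item[(i)] $\cA_m$ is a subring of $\cA_{m_0}=\End\Lambda$, and
$p^b\cA_m\subset\cA_{m+1}\subset\cA_m$.
\item[(ii)] $\Lambda$ and $\cA_m$ are $b$-split modulo $p^c$.
\item[(iii)] Let $n\leq c$ and let $\gamma\in H^1(\cA_m/p^n)$ be $m$-horizontal. If
the image of $\gamma$ in $H^1(\cA_{m_0}/p^n)$ is killed by $f^{p^m}$, then
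$p^b\gamma=0$.
\end{enumerate}
\end{prop}
\textit{Proof.} All constants in this proof are independent of $c$, $m_0$ and $m$.
We will obtain finitely many lower bounds for $b$ in terms of them, and take the
largest.

\step{1} Let $N\subset M$ be $D_m$-stable with $\nu(N)\geq0$. Suppose that sections
$w_1,\dots,w_\rho\in H^0(N/p^c)$ of size $\leq\sigma p^m$ form a basis of
$N_\eta/p$. We claim that $N$ is $b$-split modulo $p^c$ for some $b$ depending only
on $\sigma$.

Let $J\subset A/p^c$ be the ideal generated by the values of $\det_N$ on
$H^0(N/p^c)$. It is $D_m$-stable by the Leibniz rule. By Lemmas \ref{mult} and
\ref{ideal} it contains $p^b$, with $b$ depending only on $\sigma$. For any sections
$x_1,\dots,x_\rho$ of $N/p^c$, Cramer's rule reads
\begin{equation}\label{cramer}
{\det}_N(x_1,\dots,x_\rho)\cdot\mathrm{id}=\sum_i x_i\otimes x_i^*,\qquad
x_i^*={\det}_N(x_1,\dots,x_{i-1},\,\cdot\,,x_{i+1},\dots,x_\rho),
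\end{equation}
with $x_i^*\in H^0(N^\vee/p^c)$. A linear combination of such identities proves the
claim.

\step{2} Choose a $D_0$-stable lattice $N\subset E$ with $\nu(N)\geq0$, and sections
$v_1,\dots,v_r\in H^0(N/p^c)$ forming a basis of $N_\eta/p$. Take $m_0$ so large that
they have size $\leq p^{m_0}$, and put $\Lambda=N_{m_0}$. By Lemma \ref{hull}, among
the $Pv_i$ there are sections $x_1,\dots,x_r\in H^0(\Lambda/p^c)$ of size
$\leq(1+2r\beta)p^{m_0}$ which form a basis of $\Lambda_\eta/p$. Step 1 gives (ii)
for $\Lambda$.

\step{3} The lattice $\End\Lambda$ is $D_{m_0}$-stable and self-dual for the trace
pairing $\langle\ ,\ \rangle$. For $m\geq m_0$ put $M_m=(\End\Lambda)_m$. Duality
reverses inclusions and preserves stability, so $\cA_m=M_m^\vee$. The span of $1$,
$\cA_m$ and $\cA_m\cdot\cA_m$ is $D_m$-stable and contained in $\End\Lambda$, so
$\cA_m$ is a ring. Together with Lemma \ref{hull} this gives (i) for $b\geq r^2$.

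The sections $x_i\otimes x_j^*$ of $(\End\Lambda)/p^c$ form a basis at $\eta$ modulo
$p$. By the choice of $\beta$ and since $\nu(\Lambda)\geq0$, their sizes are at most
$r(1+2r\beta)p^{m_0}+\beta$. Apply Lemma \ref{hull} again. We find sections
$$
w_i=P_iv_i'\in H^0(M_m/p^c),\qquad 1\leq i\leq r^2,
$$
which form a basis of $M_{m,\eta}/p$. Here $v_i'\in H^0((\End\Lambda)/p^c)$ is one of
the $x_j\otimes x_l^*$, and $P_i$ is a monomial of level $m$ and order
$\leq2r^2p^m$. The $w_i$ have size $\leq\sigma p^m$ for a constant $\sigma$. As
$\nu(M_m)\geq0$, Step 1 gives (ii) for $M_m$, hence for $\cA_m$.

\step{4} Let $\gamma$ be as in (iii). The class
$\langle\gamma,v_i'\rangle\in H^1(\cO/p^n)$ depends only on the image of $\gamma$ in
$H^1(\cA_{m_0}/p^n)$, so it is killed by $f^{p^m}$. Since $\gamma$ is
$m$-horizontal, $\langle\gamma,w_i\rangle=P_i\langle\gamma,v_i'\rangle$. If $P$ is a
monomial of order $\leq q$, then $f^{j+q}P=P'f^j$ for an $A$-linear combination $P'$
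of the $\partial^{[\alpha]}$; this is the Leibniz rule applied to $Pf^{-j}$. Hence
$g=f^{(2r^2+1)p^m}$ kills every $\langle\gamma,w_i\rangle$.

Put $h=\det_{M_m}(w_1,\dots,w_{r^2})$. The transpose of \eqref{cramer} gives
$h\gamma=\sum\langle\gamma,w_i\rangle w_i^*$, so $gh\gamma=0$. By Lemma \ref{mult},
and because the multiplicities of $\bar f$ are bounded, $\bar g\bar h$ has
multiplicities $\leq\mu p^m$ for a constant $\mu$. The annihilator of an
$m$-horizontal class is a $D_m$-stable ideal. So $\mu!\,\gamma=0$ by Lemma
\ref{ideal}. $\square$

\section{Extension across codimension two.}

For a lattice $L$ put $\Bd=\dd C^0(L[1/p])$. This space depends only on $L[1/p]$. We
say that $L$ has \emph{exponent} $\leq t$ if $p^t$ kills the $p$-power torsion of
$H^1(L)$.

\begin{lemma}\label{torsion}
Let $L$ be a lattice of exponent $\leq t$.
\begin{enumerate}
\item[(i)] If $n\geq 0$ and $y\in C^1(L)$ lies in $\Bd+p^nC^1(L)$, then
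$p^ty\in\dd C^0(L)+p^{t+n}C^1(L)$.
\item[(ii)] If $L$ is $b$-split modulo $p^{2t}$, then $L$ has exponent $\leq b$.
\end{enumerate}
\end{lemma}
\textit{Proof.} For (i), choose $y'\in C^1(L)$ with $y-p^ny'\in\Bd$. This is a
cocycle of $L$ with torsion class, so $p^t(y-p^ny')$ is a coboundary.

For (ii), let $\epsilon_n:H^0(L/p^n)\to H^1(L)$ be the connecting homomorphism. It is
$A$-linear, and its image is the $p^n$-torsion. So any torsion class equals
$\epsilon_t(v)$ for some $v$. With $x_s,y_s$ as in the definition of a splitting,
$p^bv=\sum y_s(v)x_s$, where $y_s(v)\in A/p^t$. But
$\epsilon_t(x_s)=p^t\epsilon_{2t}(x_s)=0$, since $\epsilon_{2t}(x_s)$ is torsion.
Hence $p^b\epsilon_t(v)=0$. $\square$

\begin{theorem}\label{extension}
In the notation of Section 2.1, a convergent isocrystal $E$ on $U$ which comes from
$\Isoc^\dagger(U,Y\setminus Z)$ extends to a convergent isocrystal on $X$.
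\end{theorem}
\textit{Proof.} By full faithfulness, a direct summand of an isocrystal that extends
also extends. So we may replace $E$ by $E\oplus E^\vee$, whose determinant is
trivial. Let $b$ be as in Proposition \ref{estimates}, and apply that proposition
with $c=16b$. We will construct a module $\tE$ on $\fX$ which is glued from the same
pieces as $E$ up to a small error, and then remove the error.

We first fix some terminology. Let $\tE$ be the sheaf on $\fU$ attached to a finite
projective $A[1/p]$-module. For $m\geq m_0$ and $e>b$, a \emph{gluing of type
$(m,e)$} is a family $\iota$ of linear isomorphisms
$\iota_i:E|_{\fU_i}\to\tE|_{\fU_i}$ such that
$$
\iota_i^{-1}\iota_j\in1+p^e\cA_m\quad\text{on }\fU_i\cap\fU_j .
$$
For $m_0\leq l\leq m$ the lattice $\cA_l^\iota=\iota_i\cA_l\iota_i^{-1}$ in $\End\tE$
is independent of $i$. The $\iota_i$ identify $\cA_l^\iota/p^e$ with $\cA_l/p^e$, and
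likewise for the duals. Put
$$
z(\iota)_{ij}=\iota_i\iota_j^{-1}-1,\qquad z(\iota)\in p^eC^1(\cA_m^\iota).
$$
Then $p^{-e}z(\iota)$ is a cocycle modulo $p^e$. Denote its class by
$\delta(\iota)\in H^1(\cA_m/p^e)$. The gluing is \emph{good} if $\cA_m^\iota$ has
exponent $\leq b$. Below, $\Bd=\dd C^0(\End\tE)$.

\step{1} \textit{There is a module $\tE$ with a good gluing of type $(m_0,12b)$.}

Lift the splitting of $\Lambda$ to maps $y_i:\Lambda\to\cO^n$ and
$x_i:\cO^n\to\Lambda$ over $\fU_i$. On overlaps we have
$$
x_i\equiv x_j,\qquad y_i\equiv y_j,\qquad x_iy_j\equiv p^b\pmod{p^c}.
$$
The matrices $y_ix_i$ define an element of $M_n(A/p^c)$. Lift it to $\Pi\in M_n(A)$
and put $\pi_0=p^{-b}\Pi$. Then $\omega=\pi_0^2-\pi_0$ is divisible by $p^{c-2b}$.
Since $(2\pi_0-1)^2=1+4\omega$, the matrix
$$
\pi=\tfrac12+\tfrac12(2\pi_0-1)(1+4\omega)^{-1/2}
=\pi_0+(2\pi_0-1)\sum_{j\geq1}\tfrac12\tbinom{2j}{j}(-\omega)^j
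$$
is idempotent. It lies in $p^{-b}M_n(A)$, and $\pi\equiv p^{-b}y_ix_i$ modulo
$p^{c-3b}$.

Let $\tE=\pi\,\cO[1/p]^n$, and define $\iota_i=\pi y_i:E\to\tE$ and
$\chi_i=p^{-b}x_i:\tE\to E$. Then
$$
\chi_i\iota_j\equiv p^{-2b}(x_iy_i)(x_iy_j)\equiv1\pmod{p^{c-4b}\End\Lambda},
\qquad \iota_i\chi_i\equiv\pi\pmod{p^{c-5b}M_n(\cO)}.
$$
So both $\chi_i\iota_i$ and $\iota_i\chi_i$ are invertible, and $\iota_i$ is an
isomorphism with inverse $(\chi_i\iota_i)^{-1}\chi_i$. It follows that $\iota$ is a
gluing of type $(m_0,12b)$.

The lattice $\widetilde\Lambda=\iota_i\Lambda$ satisfies
$p^{2b}\pi\cO^n\subset\widetilde\Lambda\subset p^{-b}\cO^n$. Thus multiplication by
$p^{3b}$ on $\widetilde\Lambda$ factors through $\cO^n$, and multiplication by
$p^{6b}$ on $\cA^\iota_{m_0}=\End\widetilde\Lambda$ factors through $M_n(\cO)$. As
$H^1(\cO)$ is torsion free, $\cA_{m_0}^\iota$ has exponent $\leq6b$. It is $b$-split
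modulo $p^{12b}$ by Proposition \ref{estimates}(ii). By Lemma \ref{torsion}(ii) the
gluing is good. We keep this $\tE$ for the rest of the proof.

\step{2} \textit{If $\iota$ is a good gluing of type $(m,e)$, then $p^b\delta(\iota)$
is $m$-horizontal.}

Fix $\partial=\partial_l$, and consider the differential operators
$\Delta_{n,i}=\iota_i\partial^{[n]}\iota_i^{-1}$ on $\tE|_{\fU_i}$, for $n\leq p^m$.
With $h=\iota_i\iota_j^{-1}$, the Leibniz rule gives
\begin{equation}\label{leibniz}
\Delta_{n,i}-\Delta_{n,j}=\sum_{s=1}^n h\,\partial^{[s]}(h^{-1})\,\Delta_{n-s,j},
\end{equation}
where $\partial^{[s]}$ acts on endomorphisms through $\iota_j$. Since $\cA_m$ is
$D_m$-stable, the coefficients lie in $p^e\cA_m^\iota$. Hence the sheaf of operators
$$
L_n=\bigoplus_{s<n}\cA_m^\iota\,\Delta_{s,i}
$$
is independent of $i$, and so is the map $L_n\to\cA_m^\iota/p^e$ which takes the
coefficient of $\Delta_{0,i}=1$. The operators
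$y_{ij}=p^{-e}(\Delta_{n,j}-\Delta_{n,i})$ form a cocycle of $L_n$. By
\eqref{leibniz}, its image in $H^1(\cA_m/p^e)$ is $\partial^{[n]}\delta(\iota)$.

The class of $y$ is torsion. Indeed, $\widetilde\Delta=\pi\circ\partial$ is a global
operator on $\tE$, and $\widetilde\Delta-\Delta_{1,i}$ is linear. Therefore
$\Delta_{n,i}-\widetilde\Delta^n/n!$ is a section of $L_n[1/p]$.

We show by induction on $n$ that $L_n\simeq(\cA_m^\iota)^{\oplus n}$, the case $n=1$
being clear. Assuming this for $n$, the torsion of $H^1(L_n)$ is killed by $p^b$. So
$p^by=\dd v$ with $v\in C^0(L_n)$, and in particular
$p^b\partial^{[n]}\delta(\iota)=0$. The operators $\Delta_{n,i}-p^{e-b}v_i$ glue to a
global operator $\widetilde\Delta_n$, and
$L_{n+1}=L_n\oplus\cA_m^\iota\widetilde\Delta_n$. This completes the induction and
proves the claim.

\step{3} \textit{Let $\iota$ be a good gluing of type $(m,e)$, and suppose that
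$z(\iota)\in\Bd+p^{e'}C^1(\cA_m^\iota)$ with $e\leq e'\leq2(e-b)$. Then there is
$v\in p^{e-b}C^0(\cA_m^\iota)$ such that $\iota'_i=(1+v_i)\iota_i$ is a good gluing of
type $(m,e')$. Moreover $\cA_l^{\iota'}=\cA_l^\iota$ for $m_0\leq l\leq m$, and}
$$
z(\iota')-z(\iota)\in\Bd+p^{2(e-b)}C^1(\cA_m^\iota).
$$

Indeed, Lemma \ref{torsion}(i), applied to $p^{-e}z(\iota)$, gives
$v\in p^{e-b}C^0(\cA_m^\iota)$ with $z(\iota)\equiv\dd v$ modulo $p^{e'}$. The
$1+v_i$ are units in each ring $\cA_l^\iota$, so these lattices do not change.
Finally, $z(\iota')\equiv z(\iota)-\dd v$ modulo $p^{2(e-b)}$.

\step{4} \textit{Let $\iota$ be a good gluing of type $(m_0,e)$ with $e\geq12b$, and
put $L=\cA_{m_0}^\iota$. For every $m\geq m_0$ there is a good gluing $\iota^m$ of type
$(m,e-b)$ with $\cA_{m_0}^{\iota^m}=L$ and}
\begin{equation}\label{close}
z(\iota^m)-z(\iota)\in\Bd+p^{2e-6b}C^1(L).
\end{equation}

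The point is that the accuracy $e-b$ does not deteriorate as $m$ grows. Take
$\iota^{m_0}=\iota$, and suppose that $\iota^m$ has been constructed. By Proposition
\ref{estimates}(i) it is also a gluing of type $(m+1,e-2b)$, and multiplication by
$p^b$ on $L'=\cA_{m+1}^{\iota^m}$ factors through $\cA_m^{\iota^m}$. So $L'$ has
exponent $\leq2b$. It is $b$-split modulo $p^{4b}$ by Proposition
\ref{estimates}(ii). By Lemma \ref{torsion}(ii), $\iota^m$ is good as a gluing of type
$(m+1,e-2b)$.

Put $y=p^{-(e-2b)}z(\iota^m)\in C^1(L')$, and let $\gamma$ be the class of $p^by$ in
$H^1(L'/p^{3b})=H^1(\cA_{m+1}/p^{3b})$. It is $(m+1)$-horizontal by Step 2. By
\eqref{close} we have $y\in\Bd+p^{2b}C^1(L)$. So by Lemma \ref{torsion}(i) the image
of $\gamma$ in $H^1(L/p^{3b})$ is zero. Proposition \ref{estimates}(iii) now gives
$p^b\gamma=0$. That is, $p^{2b}y\in\dd C^0(L')+p^{3b}C^1(L')$, whence
$$
z(\iota^m)\in\Bd+p^{e-b}C^1(L').
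$$
Apply Step 3 to the type $(m+1,e-2b)$, with $e'=e-b$. We obtain a good gluing
$\iota^{m+1}$ of type $(m+1,e-b)$ such that
$z(\iota^{m+1})-z(\iota^m)\in\Bd+p^{2e-6b}C^1(L')$. Since $L'\subset L$, it satisfies
\eqref{close}.

\step{5} \textit{With $\iota$ and $L$ as in Step 4, there is
$v\in p^{e-b}C^0(L)$ such that $(1+v_i)\iota_i$ is a good gluing of type
$(m_0,e+1)$.}

Put $n=3b+1$, and let $\delta$ be the class of $p^{-e}z(\iota)$ in $H^1(L/p^n)$.
Choose $m\geq m_0$ so large that $f^{p^m}\delta=0$. Let $\gamma\in H^1(\cA_m/p^n)$ be
the reduction of $p^b\delta(\iota^m)$. It is represented by $p^{-(e-2b)}z(\iota^m)$,
and is $m$-horizontal by Step 2.

The cochain $y=p^{-(e-b)}(z(\iota^m)-z(\iota))$ belongs to $C^1(L)$, and by
\eqref{close} also to $\Bd+p^{e-5b}C^1(L)$. By Lemma \ref{torsion}(i), $p^by$ is a
coboundary modulo $p^{e-4b}$. Since $e-4b\geq n$, the image of $\gamma$ in
$H^1(L/p^n)$ equals $p^{2b}\delta$. This class is killed by $f^{p^m}$, so
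$p^b\gamma=0$ by Proposition \ref{estimates}(iii). Hence $p^{3b}\delta=0$ in
$H^1(L/p^{3b+1})$, which implies $z(\iota)\in\Bd+p^{e+1}C^1(L)$. The claim follows
from Step 3.

\step{6} Start with the gluing of Step 1 and apply Step 5 for $e=12b,12b+1,\dots$.
The lattice $L$ stays the same, and the corrections $1+v_i$ tend to $1$ in the
$p$-adically complete rings $L(\fU_i)$. So the $\iota_i$ converge to isomorphisms
which agree on overlaps. Thus $E\simeq\tE$ as a module on $\fU$.

Since $H^0(\cO)=A$, the global sections of $\tE$ over $\fU$ form the projective module
$\pi A[1/p]^n$. The connection of $E$ therefore defines an integrable connection on
this module. It is convergent on the dense open subset $U$, hence on $X$. This is the
required extension. $\square$

\section{Equivalences of categories.}

We now drop the assumption that $X$ is affine and has coordinates.

\begin{theorem}\label{equivalence}
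Let $Y$ be an irreducible normal proper variety over a perfect field of
characteristic $p$. Let $X\subset Y$ be a non-empty smooth open subset and
$Z\subset Y$ a closed subset of codimension $\geq2$. Put $U=X\setminus Z$ and
$Z_\infty=Z\setminus X$.
\begin{enumerate}
\item[(i)] The restriction functor
$\Isoc^\dagger(X,Y\setminus Z_\infty)\to\Isoc^\dagger(U,Y\setminus Z)$ is an
equivalence.
\item[(ii)] If $X$ is proper, or more generally if $Y\setminus X$ has codimension
$\geq2$, then $\Isoc(X)\to\Isoc(U)$ is an equivalence. In particular
$\pi_1^{\rm conv}(U,x)\to\pi_1^{\rm conv}(X,x)$ is an isomorphism for every
$x\in U(k)$.
\item[(iii)] The functor $\Isoc(\mathbb A^2)\to\Isoc(\mathbb A^2\setminus\{0\})$ is not
essentially surjective, and the functor $\Isoc(\mathbb A^1)\to\Isoc(\mathbb G_m)$ is
not full.
\end{enumerate}
\end{theorem}
\textit{Proof.} Cover $X$ by affine open subsets $X'$ with \'etale coordinates. By
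Section 2.1 and descent, restriction across $Z$ is fully faithful on every open subset
of $X$. An object of $\Isoc^\dagger(U,Y\setminus Z)$ restricts to
$\Isoc^\dagger(X'\setminus Z,Y\setminus Z)$, so its underlying convergent isocrystal
extends to each $X'$ by Theorem \ref{extension}. These extensions glue to one on $X$,
by full faithfulness.

The open sets $X$ and $Y\setminus Z$ cover $Y\setminus Z_\infty$, and their
intersection is $U$. Hence
$$
\Isoc^\dagger(X,Y\setminus Z_\infty)\simeq
\Isoc(X)\times_{\Isoc(U)}\Isoc^\dagger(U,Y\setminus Z).
$$
We have just shown that the projection to the second factor is an equivalence, which
is (i). For (ii), replace $Z$ by $Z\cup(Y\setminus X)$. Then $Y\setminus Z=U$ and
$Y\setminus Z_\infty=X$, so (ii) is a special case of (i). Part (iii) follows from
Lemmas \ref{plane} and \ref{line}. $\square$

\bigskip\noindent
\textbf{Remark.} When $Z\subset X$ and $Y$ is proper, part (i) removes the Frobenius
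structure from \cite[Theorem 3.1]{Sh}, and part (iii) shows that properness cannot then
be dropped. Shiho's theorem also propagates overconvergence across the points of
$Z_\infty$. We make no claim about that statement without Frobenius.

\begin{thebibliography}{SGA2}

\bibitem[Ab]{Ab} T. Abe, \textit{Some notes on Tsuzuki's full faithfulness conjecture},
Int. Math. Res. Not. (2011).

\bibitem[Ba]{Ba} V. Baranovsky, \textit{Algebraization of bundles on non-proper
schemes}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[Be1]{Be1} P. Berthelot, \textit{$\mathcal D$-modules arithm\'etiques I.
Op\'erateurs diff\'erentiels de niveau fini}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996),
185--272.

\bibitem[Be2]{Be2} P. Berthelot, \textit{Cohomologie rigide et cohomologie rigide \`a
supports propres, premi\`ere partie}, Pr\'epublication 96-03, Universit\'e de Rennes 1,
1996.

\bibitem[DR]{DR} B. Dwork, P. Robba, \textit{Effective $p$-adic bounds for solutions of
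homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980),
559--577.

\bibitem[ES]{ES} H. Esnault, A. Shiho, \textit{Convergent isocrystals on simply
connected varieties}, Ann. Inst. Fourier 68 (2018), 2109--2148.

\bibitem[K1]{K1} K. S. Kedlaya, \textit{Semistable reduction for overconvergent
$F$-isocrystals I: Unipotence and logarithmic extensions}, Compos. Math. 143 (2007),
1164--1212.

\bibitem[K2]{K2} K. S. Kedlaya, \textit{Notes on isocrystals}, J. Number Theory 237
(2022), 353--394.

\bibitem[LZ]{LZ} A. Langer, L. Zhang, \textit{Isocrystals on unibranch varieties and
open immersions}, arXiv:2608.26393.

\bibitem[Og]{Og} A. Ogus, \textit{$F$-isocrystals and de Rham cohomology II: Convergent
isocrystals}, Duke Math. J. 51 (1984), 765--850.

\bibitem[SGA2]{SGA2} A. Grothendieck, \textit{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

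\bibitem[Sh]{Sh} A. Shiho, \textit{Purity for overconvergence}, Selecta Math. (N.S.) 17
(2011); arXiv:1007.3345.

\end{thebibliography}

\end{document}
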